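\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\X}{\mathcal X}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\bM}{\mathbf M}
\newcommand{\bP}{\mathbf P}
\newcommand{\vel}{\mathsf v}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{Long time and global solutions for 1D quasilinear Klein--Gordon flows}
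\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study scalar quasilinear Klein--Gordon equations on $\R$ with quadratic and higher nonlinearities, for data of size $\epsilon$ in an unweighted Sobolev space of high order. Huang, Ifrim and Tataru showed that the solutions stay of size $\epsilon$ for $|t|\lesssim\epsilon^{-4}$. We go beyond this time scale using an explicit function $\Gamma$, computed from the quadratic and cubic terms. If $\Gamma$ is real, as it is for every variational equation, the solutions stay of size $\epsilon$ for $|t|\lesssim\epsilon^{-8}$. If $\Gamma$ is negative, they are global. If $\Gamma$ is not real, some solutions grow by any prescribed factor in time $O(\epsilon^{-4})$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We consider the initial value problem on the real line for the equation
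\[
-g^{\alpha\beta}(u,\partial u)\partial_\alpha\partial_\beta u+mu=f(u,\partial u),\qquad m>0 .
\]
The unknown $u$ is real, $g$ and $f$ are smooth and real, $g(0,0)$ is the Minkowski metric, and $f$ vanishes to second order at the origin. Dividing by $-g^{00}$, rescaling, and renaming $g$ and $f$, we arrive at
\begin{equation}\label{kg}
u_{tt}-u_{xx}+u=N,\qquad N=2g^{01}u_{tx}+(g^{11}-1)u_{xx}+f .
\end{equation}
We write $u[t]=(u(t),u_t(t))$ and $\cH^s=H^s(\R)\times H^{s-1}(\R)$. The only assumption on the data is
\begin{equation}\label{small}
\|u[0]\|_{\cH^s}\le\epsilon\ll1 ;
\end{equation}
in particular there are no spatial weights.

For $s\ge 29/4$, Huang, Ifrim and Tataru \cite{HIT} proved that the solution exists and has size $O(\epsilon)$ for $|t|\le c\epsilon^{-4}$. This article has two aims:
\begin{enumerate}[label=(\roman*)]
\item to determine exactly which equations keep their solutions of size $O(\epsilon)$ beyond that time scale;
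\item for those equations, to extend the lifespan to $\epsilon^{-4}\cdot\epsilon^{-4}=\epsilon^{-8}$, and to infinity under a sign condition.
\end{enumerate}

\subsection{The main results}
Regard $N$ as a function of $Z=(u,u_t,u_x,u_{tx},u_{xx})$ and write
\[
N=N_2(Z,Z)+N_3(Z,Z,Z)+O(|Z|^4),
\]
where $N_2,N_3$ are symmetric multilinear forms, extended to $\mathbb C^5$. Let $\omega=\omega(\xi)=\sqrt{1+\xi^2}$. The wave $e^{ik(x\xi-t\omega)}$ corresponds to the vector
\[
Z_k=(1,\,-ik\omega,\,ik\xi,\,k^2\omega\xi,\,-k^2\xi^2).
\]
The self-interaction of a wave of frequency $\xi$ is measured by
\begin{equation}\label{Gamma}
\Gamma(\xi)=3N_3(Z_1,Z_1,Z_{-1})+4N_2(Z_1,Z_0)N_2(Z_1,Z_{-1})-\tfrac23N_2(Z_2,Z_{-1})N_2(Z_1,Z_1).
\end{equation}

\begin{definition}
The equation \eqref{kg} is \emph{conservative} if $\Gamma(\xi)\in\R$ for all $\xi\in\R$. It is \emph{defocusing} if $\Gamma(\xi)<0$ for all $\xi\in\R$.
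\end{definition}

Our first result doubles the exponent in the lifespan.

\begin{theorem}\label{t:long}
Assume that \eqref{kg} is conservative, and let $s$ be sufficiently large. Then there is $c>0$ so that, for all small $\epsilon$ and all data satisfying \eqref{small}, the solution exists on $[-c\epsilon^{-8},c\epsilon^{-8}]$ and satisfies $\|u[t]\|_{\cH^s}\lesssim\epsilon$ there.
\end{theorem}

In the defocusing case there is no restriction on time.

\begin{theorem}\label{t:global}
Assume that \eqref{kg} is defocusing, and let $s$ be sufficiently large. Then for all small $\epsilon$ and all data satisfying \eqref{small} the solution is global, and
\[
\sup_{t\in\R}\|u[t]\|_{\cH^s}\lesssim\epsilon,\qquad \|\langle D\rangle^{s/2}u\|_{L^6(\R\times\R)}\lesssim\epsilon^{2/3}.
\]
\end{theorem}

The hypothesis of Theorem~\ref{t:long} cannot be weakened. Whenever it fails, the $O(\epsilon)$ bound of \cite{HIT} does not extend to any longer time scale.

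\begin{theorem}\label{t:growth}
Assume that \eqref{kg} is not conservative, and let $s\ge1$ and $A>1$. Then there is $C_A$ so that for each small $\epsilon$ there are a time $t_*$ with $|t_*|\le C_A\epsilon^{-4}$, and a smooth solution defined between the times $0$ and $t_*$, with
\[
\|u[0]\|_{\cH^s}\le\epsilon,\qquad \|u[t_*]\|_{\cH^1}\ge A\epsilon .
\]
\end{theorem}

\begin{remark}[Examples]\label{r:ex}
Every Lagrangian $\frac12(u_t^2-u_x^2-u^2)+O(|(u,\partial u)|^3)$, smooth in $(u,\partial u)$, gives a conservative equation; see Remark~\ref{r:var}. So does every $N$ which is even in $(u_t,u_x)$, directly by \eqref{Gamma}. Some explicit values are
\[
\begin{aligned}
N&=\alpha u^2+\beta u^3: &\Gamma&=\tfrac{10}3\alpha^2+3\beta,\\
N&=\partial_x(\alpha u_x^2+\beta u_x^3)-\kappa u^3: &\Gamma&=-\tfrac83\alpha^2\xi^6-3\beta\xi^4-3\kappa,\\
N&=u_t^3: &\Gamma&=-3i\omega^3 .
\end{aligned}
\]
Thus Theorem~\ref{t:global} applies, for instance, to $u_{tt}-(1+u_x)u_{xx}+u+u^3=0$. The Euler--Poisson system for electrons, in its Lagrangian form $u_{tt}+\partial_xp(1+u_x)+u=0$ with $p'(1)=-1$, is covered by Theorem~\ref{t:long}. It is not covered by Theorem~\ref{t:global}, since $\Gamma(0)=0$.
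\end{remark}

\begin{remark}
We do not track the lower bound for $s$ in Theorems~\ref{t:long} and \ref{t:global}, and it is larger than the one in \cite{HIT}. Theorem~\ref{t:growth} asserts growth, not blow-up. We make no claim about the periodic problem.
\end{remark}

The proofs use two normal form variables. The first loses derivatives, but it solves an equation with constant linear part and an exact cubic structure. The loss is harmless in any term with three high frequency inputs, because $s$ is large. The second loses no derivatives, and it handles a high frequency wave crossing a low frequency background. We combine the two through density-flux identities and interaction Morawetz estimates.

\medskip
The sections are arranged in the following way.
\begin{enumerate}[label=(\roman*)]
\item Section~\ref{s:not} sets up the multilinear calculus. The two normal forms are built in Sections~\ref{s:nf} and \ref{s:para}.
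\item Section~\ref{s:boot} states the bootstrap proposition and derives multilinear bounds from its hypotheses. The energy bounds are improved in Section~\ref{s:energy}, and the space-time bounds in Section~\ref{s:mor}.
\item Theorems~\ref{t:long} and \ref{t:global} are deduced in Section~\ref{s:life}, and Theorem~\ref{t:growth} is proved in Section~\ref{s:growth}.
\end{enumerate}

\subsection{Previous work}
For localized data, almost global existence in one dimension goes back to Moriyama, Tonegawa and Tsutsumi \cite{MTT}. Delort \cite{D01} obtained global solutions for compactly supported data under a null condition, which plays there the role that the reality of $\Gamma$ plays here. Weaker spatial decay was allowed by Stingo \cite{St} for cubic equations, and by Hou, Tao and Yin \cite{HTY} in an almost global result for semilinear ones.

Without localization, Delort \cite{D97} reached the time scale $\epsilon^{-4}$, up to a logarithm, for semilinear equations with a null condition. The $\epsilon^{-4}$ bound for general equations is in \cite{HIT}; see also Hou and Yin \cite{HY}. The proof in \cite{HIT} combines normal forms \cite{Sh} and modified energies \cite{HITW} with the $L^4_tL^\infty_x$ Strichartz estimate, so the cubic terms are treated as a perturbation. Theorem~\ref{t:growth} shows that no argument which ignores their structure can give an $O(\epsilon)$ bound for longer times.

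Ifrim and Tataru conjectured that one dimensional cubic dispersive flows with small nonlocalized data have global solutions in the defocusing case, and lifespan $\epsilon^{-8}$ in the conservative case; see the survey \cite{ITs}. They proved this for semilinear \cite{IT1,IT2} and quasilinear \cite{IT3} Schr\"odinger flows. In \cite{IT4} they proved the global result for semilinear flows with general dispersion relations, including Klein--Gordon half-waves. These papers assume phase rotation symmetry, which excludes quadratic terms. The recent work \cite{IPT} treats a quadratic quasilinear flow, gravity waves, for interfaces of dimension at least two.

Theorems~\ref{t:long} and \ref{t:global} establish the two conjectures for \eqref{kg} at high regularity, and our strategy is that of \cite{IT1,IT2,IT3,IT4}. From those papers we take the joint bootstrap of energy, bilinear $L^2$ and $L^6$ bounds, the corrected density-flux identities with the underlying quartic division lemma, the sign of the sextic Morawetz term, and the iteration from $\epsilon^{-6}$ to $\epsilon^{-8}$. They build in turn on energy corrections \cite{I1}, interaction Morawetz estimates \cite{I2,PV} and frequency envelopes \cite{Tao}. The wave packet mechanism behind Theorem~\ref{t:growth} is their heuristic reason for the conservative assumption \cite{IT3,ITs}. Diagonalizing before taking a normal form, as we do in Section~\ref{s:para}, follows Alazard and Delort \cite{AD}. What is added here is the treatment of quadratic quasilinear terms and of interactions without phase rotation symmetry. We also need only the diagonal value of the cubic symbol to be real, and not its gradient as in \cite{IT3,IT4}. This is what makes our condition both necessary and sufficient.

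\section{Notations and preliminaries}\label{s:not}

\subsection{Notations}
The letter $K$ stands for exponents which may change from line to line but \emph{do not depend on $s$}. Finitely many occur, and $s$ is taken large compared with all of them. Implicit constants may depend on $s$ and on the equation.

The parameters $\lambda,\mu,\nu$ range over $\{1,2,4,\dots\}$. We fix a smooth even partition of unity $1=\sum\chi_\lambda$. Here $\chi_1$ equals $1$ on $[-1,1]$ and is supported in $[-2,2]$, and for $\lambda\ge2$ we have $\chi_\lambda(\xi)=\chi(|\xi|/\lambda)$ with $\chi$ supported in $[\frac12,2]$. We set $z_\lambda=\chi_\lambda(D)z$ and $z_\lambda^+=\chi(D/\lambda)z$. Translates are denoted by $z^h(x)=z(x+h)$.

We use the classical local theory \cite{Kato,Hor}. For $s>5/2$, small data in $\cH^s$ give unique local solutions which depend continuously on the data. They can be continued, along with any higher regularity, as long as the $\cH^s$ norm stays small. It is therefore enough to prove a priori bounds for $H^\infty$ solutions.

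We work with the complex unknown $z=u+i\omega(D)^{-1}u_t$, for which $\|z\|_{H^s}=\|u[t]\|_{\cH^s}$. This norm is always assumed to be small. The equation becomes
\begin{equation}\label{z-eq}
(\partial_t+i\omega(D))z=i\omega(D)^{-1}N=\cN(z)+\cR ,
\end{equation}
where $\cN$ comes from the Taylor polynomial of $N$ of degree six. Our control parameters are
\[
\A=\A(z)=\sum_\nu\nu^{s/2}\|z_\nu\|_{L^\infty},\qquad e_\lambda=\sum_{\nu\gtrsim\lambda}(\nu/\lambda)^K\|z_\nu\|_{L^2}.
\]
The inequalities of Bernstein, Young and Moser give
\begin{equation}\label{basic}
\A+\|\lambda^se_\lambda\|_{\ell^2}\lesssim\|z\|_{H^s},\qquad \|\cR\|_{H^{s-1}}\lesssim\A^6\|z\|_{H^s}.
\end{equation}

\subsection{Multilinear forms}
A smooth symbol $m$ on $\R^n$ is \emph{temperate} if $|\partial^\alpha m(\xi)|\le C_\alpha\langle\xi\rangle^{K_\alpha}$ for all $\alpha$. If $m$ depends on dyadic parameters, these bounds must be uniform in them. The symbols of all forms below are temperate, and none depends on $s$. For a \emph{signature} $\sigma\in\{+,-\}^n$ we put
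\[
\Xi=\sum\sigma_j\xi_j,\qquad\Omega=\sum\sigma_j\omega(\xi_j).
\]
The \emph{form} of degree $n$ with signature $\sigma$ and symbol $m$ is
\[
M(y_1,\dots,y_n)(x)=(2\pi)^{-n}\int m(\xi)e^{ix\Xi}\prod_{\sigma_j=+}\hat y_j(\xi_j)\prod_{\sigma_j=-}\overline{\hat y_j(\xi_j)}\,d\xi .
\]
A signature is \emph{neutral} if $\sum\sigma_j=0$. The \emph{diagonal} is the line $\xi_1=\dots=\xi_n$. A \emph{null factor} is a difference $\xi_i-\xi_j$ with $\sigma_i\ne\sigma_j$.

An \emph{expression} is a finite sum of terms $M(z)=M(z,\dots,z)$. We merge terms whose signatures agree up to order, and symmetrize among slots of equal sign. The symbols of an expression are then unique. The neutral quartic one is always written with signature $(+,-,+,-)$. If $M'(z)$ is the real differential, and $\Omega M$ is the form with symbol $\Omega m$, then along \eqref{z-eq}
\begin{equation}\label{dM}
\partial_xM(z)=i(\Xi M)(z),\qquad \partial_tM(z)=-i(\Omega M)(z)+M'(z)(\cN(z)+\cR).
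\end{equation}

A \emph{block} $\vec\nu$ is the support of a product $\prod\chi_{\nu_j}(\xi_j)$. When estimating on a block we relabel the entries so that $\nu_1\ge\dots\ge\nu_n$. Let $\|m\|_{\vec\nu}$ be the infimum of the total masses of the measures whose Fourier transform equals $m$ on the block. This norm is submultiplicative. Moreover $M(z_{\nu_1},\dots,z_{\nu_n})$ is a superposition, of mass $\lesssim\|m\|_{\vec\nu}$, of products of translates of the $z_{\nu_j}$ or their conjugates. If $|\partial^\alpha m|\le A\prod\nu_j^{-\alpha_j}$ for $|\alpha|\le n+1$ on a fixed enlargement of the block, then $\|m\|_{\vec\nu}\lesssim A$. In particular $\|m\|_{\vec\nu}\lesssim\nu_1^K$ for every temperate symbol.

\begin{definition}
An expression depending on $\lambda$ belongs to $\F_p=\F_p(\lambda)$ if its symbols vanish on a block unless at least $p$ of the $\nu_j$ are $\gtrsim\lambda$. It belongs to $\F_p^k$ if in addition
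\[
\|m\|_{\vec\nu}\lesssim\lambda^k\,\Pi_p^K,\qquad\Pi_p=\lambda^{-p}\nu_1\cdots\nu_n .
\]
We append $[n]$, as in $\F_p^k[n]$, if all terms have degree at least $n$. The same notation is used when the entries are different translates of $z$.
\end{definition}

Thus $k$ counts derivatives when exactly $p$ inputs have frequency about $\lambda$. Polynomial losses in the other frequencies are allowed.

\begin{lemma}\label{l:calc}
\begin{enumerate}[label=(\alph*)]
\item Every expression lies in $\F_0^0$, and every element of $\F_p$ lies in some $\F_p^K$. Also $\F_{p+1}\subset\F_p^k$ for each fixed $k$, and $\F_p^k\cdot\F_{p'}^{k'}\subset\F_{p+p'}^{k+k'}$.
\item If $M\in\F_p^k[n]$, then $\partial_xM\in\F_p^{k+1}[n]$ and $M'(z)\cN(z)\in\F_p^{k+1}[n+1]$.
\item At fixed time we have
\begin{align}
\|M(z)\|_{H^{s-K}}&\lesssim\A^{n-1}\|z\|_{H^s}, && M\in\F_0[n],\label{ft0}\\
\|M(z)\|_{L^{2/p}}&\lesssim\lambda^k\A^{n-p}e_\lambda^p, && M\in\F_p^k[n],\ p=1,2,\label{ft1}\\
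\|M'(z)y\|_{L^1\cap L^\infty}&\lesssim\lambda^{K-ps}\|z\|_{H^s}^{n-1}\|y\|_{H^{s-1}}, && M\in\F_p[n],\ p\ge2 .\label{ft2}
\end{align}
The last bound, with $y=z$, also holds for $M(z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $p$ inputs are $\gtrsim\lambda$, then $\Pi_p\gtrsim1$, all frequencies are $\lesssim\lambda\Pi_p$, and the frequencies of the other inputs are $\lesssim\Pi_p$. If $p+1$ inputs are $\gtrsim\lambda$, then $\Pi_p\gtrsim\nu_1\gtrsim\lambda$. This proves (a) and the claim about $\partial_xM$.

The symbols of $\cN$ have block norms $\lesssim\nu_1'(\nu_2')^K$, where $\nu_1'\ge\nu_2'$ are the two largest input frequencies. Indeed, for $\nu_2'\ll\nu_1'$ the factor $\omega(D)^{-1}$ recovers one of the two derivatives. The output frequency of $\cN$ is $\lesssim\nu_1'$. So $M'(z)\cN(z)$ still has $p$ inputs $\gtrsim\lambda$ without counting $\nu_2'$, and $\nu_1'(\nu_2')^K\lesssim\lambda\Pi_p^{K+1}$. The sum over the output frequency is geometric, and (b) follows.

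For \eqref{ft0} and \eqref{ft1}, place the highest input, respectively the $p$ highest inputs, in $L^2$ and the others in $L^\infty$. For \eqref{ft2} use H\"older's and Bernstein's inequalities.
\end{proof}

\section{Normal form analysis}\label{s:nf}

This section is purely algebraic. We describe the resonances, remove the nonresonant terms from the equation, and identify $\Gamma$ in what is left.

For the signature $(+,-,+,-)$ we parametrize the hyperplane $\Xi=0$ by
\begin{equation}\label{param}
(\xi_1,\xi_2,\xi_3,\xi_4)=(\xi+\alpha+\beta,\ \xi+\alpha-\beta,\ \xi-\alpha-\beta,\ \xi-\alpha+\beta).
\end{equation}
There we have
\begin{equation}\label{Omega}
\Omega=4\alpha\beta\kappa,\qquad\kappa=\frac14\int_{-1}^1\int_{-1}^1\omega''(\xi+\alpha x+\beta y)\,dx\,dy .
\end{equation}
Since $\omega''=\omega^{-3}$, both $\kappa$ and $1/\kappa$ are temperate.

\begin{lemma}[Division]\label{l:div}
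Let $r$ be a temperate symbol with signature $\sigma$. The following decompositions hold with temperate coefficients.
\begin{enumerate}[label=(\alph*)]
\item If $n\in\{3,4\}$ and $\sigma$ is not neutral, then $|\Omega|\gtrsim\langle\xi\rangle^{-1}$ on $\Xi=0$, and $r=\Omega m+\Xi p$.
\item If $\sigma=(+,-,+,-)$, and $r$ is symmetrized and vanishes on the diagonal, then
\[
r=\Omega m+\Xi p+(\xi_1-\xi_2)(\xi_3-\xi_4)r'+(\xi_1-\xi_4)(\xi_3-\xi_2)r''.
\]
\item If $\sigma$ is not neutral, or if $r$ vanishes on the diagonal, then $r=\Omega m+\sum_{\sigma_i\ne\sigma_j}(\xi_i-\xi_j)r_{ij}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Taylor's formula, a temperate symbol which vanishes on the common kernel of some linear forms is a combination of these forms with temperate coefficients. In (a) and (b) we may therefore work on $\Xi=0$, and then extend the coefficients by a linear projection.

(a) If all signs agree then $|\Omega|\ge1$. Otherwise $k=n-1\ge2$ signs agree, and $|\Omega|=|\sum_1^k\omega(\xi_j)-\omega(\sum_1^k\xi_j)|$. The triangle inequality in $\R^2$ gives $(\sum_1^k\omega(\xi_j))^2\ge k^2+(\sum_1^k\xi_j)^2$. Hence $|\Omega|\ge(k^2-1)/(2\sum_1^k\omega(\xi_j))$, and we take $m=r/\Omega$.

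(b) Exchanging $\xi_1$ with $\xi_3$ and $\xi_2$ with $\xi_4$ sends $(\alpha,\beta)$ to $(-\alpha,-\beta)$. So $r$ is even in $(\alpha,\beta)$ and vanishes at $(0,0)$. It is therefore a combination of
\[
4\alpha\beta=\Omega/\kappa,\qquad4\beta^2=-(\xi_1-\xi_2)(\xi_3-\xi_4),\qquad4\alpha^2=-(\xi_1-\xi_4)(\xi_3-\xi_2).
\]

(c) If all signs agree, take $m=r/\Omega$. Otherwise the common kernel of the null factors is the diagonal, so we only need $r-\Omega m$ to vanish there. Take $m=r/(\omega(\xi_1)\sum\sigma_j)$ if $\sigma$ is not neutral, and $m=0$ if it is.
\end{proof}

\begin{proposition}[Normal form with loss]\label{p:nf}
There is an expression $B$, with terms of degree two and three, so that $v=z+B(z)$ solves
\begin{equation}\label{v-eq}
(\partial_t+i\omega(D))v=C(z)+\cN_4(z)+\cR+B'(z)\cR .
\end{equation}
Here $\cN_4\in\F_0[4]$, and $C$ is a form of signature $(+,-,+)$ whose symbol $\mathsf c$ satisfies
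\begin{equation}\label{gamma}
\gamma(\xi):=\mathsf c(\xi,\xi,\xi)=\frac{i\Gamma(\xi)}{8\omega(\xi)}.
\end{equation}
\end{proposition}

\begin{proof}
Up to terms of higher degree, $\partial_t+i\omega(D)$ multiplies the symbol of a form of degree $k$ by $i(\omega(\Xi)-\Omega)$. Apply Lemma~\ref{l:div}(a) with an extra entry of sign $-$ and frequency $\Xi$. For $k=2,3$ it shows that this factor has a temperate inverse unless $\sum\sigma_j=1$. We can thus remove all quadratic terms, and then all cubic terms except those of signature $(+,-,+)$.

This computation is an identity between symbols. We may therefore test it on a trigonometric polynomial which solves \eqref{kg} up to third order, and we use the Stokes wave. Fix $\xi$, and let $\zeta=\zeta_0(t)e^{ix\xi}$ be a small solution of $\zeta_t=-i\omega\zeta+\frac{i\Gamma}{2\omega}|\zeta|^2\zeta$. Then $(\partial_t^2-\partial_x^2+1)\zeta=\Gamma|\zeta|^2\zeta+O(|\zeta|^5)$. To leading order the same operator multiplies $\zeta^j\bar\zeta^l$ by $1-(j-l)^2$. Put
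\[
u=2N_2(Z_1,Z_{-1})|\zeta|^2+2\Re\big(\zeta-\tfrac13N_2(Z_1,Z_1)\zeta^2+a_3\zeta^3\big).
\]
In \eqref{kg} the quadratic terms cancel. The $\zeta^2\bar\zeta$ terms cancel by \eqref{Gamma}, and the $\zeta^3$ terms cancel for a suitable $a_3$. The corresponding $z$ and $v$ equal $2\zeta$ plus monomials in $\zeta,\bar\zeta$ of higher degree. Those monomials contribute nothing to the coefficient of $\zeta^2\bar\zeta$ in $(\partial_t+i\omega(D))v$. Comparing this coefficient on the two sides of \eqref{v-eq} gives $i\Gamma/\omega=8\gamma$.
\end{proof}

So the equation is conservative exactly when $\Re\gamma=0$. The next lemma shows that this condition does not depend on how the quadratic terms are removed.

\begin{lemma}\label{l:inv}
Let $M,P\in\F_0[2]$, and let $R$ be the expression $\partial_tM+\partial_xP$, computed by \eqref{dM} without $\cR$. Assume that $R\in\F_0[4]$. Then the neutral quartic symbol of $R$ equals $2\Re\gamma(\xi)\,m(\xi,\xi)$ on the diagonal, where $m$ is the neutral quadratic symbol of $M$.
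\end{lemma}

\begin{proof}
We compute modulo terms of degree at least five. Iterating $z=v-B(z)$ gives $M(z)=\hat M(v)$ and $P(z)=\hat P(v)$, where $\hat M$ has the same quadratic part $M_2$ as $M$. By \eqref{v-eq} we have $R(z)=\hat R(v)$, where $\hat R$ is the sum of $M_2'(v)C(v)$ and the forms with symbols $-i\Omega\hat m+i\Xi\hat p$. Since $R\in\F_0[4]$, the quadratic and then the cubic parts of $\hat R$ vanish, and $R$ and $\hat R$ have the same quartic part. For a neutral signature, $\Omega=\Xi=0$ on the diagonal. Only $M_2'(v)C(v)$ is left, and it gives the stated value.
\end{proof}

\begin{remark}\label{r:var}
For a variational equation, apply the lemma to the Taylor polynomials of the energy density and its flux. The quartic part of $R$ vanishes and $m(\xi,\xi)>0$, so the equation is conservative.
\end{remark}

\section{The paradifferential normal form}\label{s:para}

We now remove the quadratic terms at a fixed high frequency without losing derivatives. No condition on $\Gamma$ is used. We treat positive frequencies. The reflection $x\to-x$, which preserves the class of equations and replaces $\Gamma(\xi)$ by $\Gamma(-\xi)$, takes care of the negative ones.

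A \emph{coefficient} is a smooth function of $u$, $u_t$ and finitely many of their $x$-derivatives, which vanishes at the origin. By \eqref{kg}, the time derivative of a coefficient is a coefficient. Throughout this section $\lambda\ge2^{10}$, and $\theta^\flat=\chi_1(2^8D/\lambda)\theta$.

\begin{proposition}\label{p:para}
There is a real coefficient $a$, and for each $\lambda$ a function $W_\lambda$ determined by $z(t)$, so that with
\[
\cL=\partial_t+i\omega(D)+a^\flat\partial_x+\tfrac12a^\flat_x
\]
we have
\begin{equation}\label{W}
W_\lambda=z_\lambda^++B_\lambda(z)+E_\lambda,\qquad\cL W_\lambda=C_\lambda(z)+F_\lambda .
\end{equation}
Here $B_\lambda\in\F_1^0[2]$, $C_\lambda\in\F_1^0[3]$, the three parts of $W_\lambda$ have frequencies in $[\lambda/4,4\lambda]$, and at fixed time
\begin{equation}\label{EF}
\|E_\lambda\|_{L^2}\lesssim\A^6e_\lambda,\qquad\|\lambda^sF_\lambda\|_{\ell^2_\lambda L^2}\lesssim\A^6\|z\|_{H^s}.
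\end{equation}
\end{proposition}

\begin{proof}
Let $\G^k[n]$ be the class of sums $M(z)+F$ with $M\in\F_1^k[n]$ and $\|\lambda^{s-k}F\|_{\ell^2_\lambda L^2}\lesssim\A^6\|z\|_{H^s}$. A coefficient $\theta$ is the sum of its Taylor polynomial of degree five and a remainder of size $O(\A^6)$ in $W^{2,\infty}$. In $\theta-\theta^\flat$ the polynomial part belongs to $\F_1$, and the remainder is $O(\lambda^{-2}\A^6)$ in $L^\infty$. Hence Lemma~\ref{l:calc} gives
\begin{equation}\label{G-rule}
\theta\,\G^k[n]+\theta^\flat\G^k[n]\subset\G^k[n+1],\qquad(\theta-\theta^\flat)\,\G^k[n]\subset\G^{k-2}[n+1].
\end{equation}
For smooth $\varphi$ supported in $[\frac12,2]$ set $z_\varphi=\varphi(D/\lambda)z$ and $z_\varphi^*=\varphi(D/\lambda)\bar z$. The letter $\ell$ denotes linear coefficients. We write $\equiv$ for equality modulo $\G^{-1}[2]+\G^0[3]$ and finite sums of terms $\ell z_\varphi^*$.

\medskip
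\emph{Step 1: Paralinearization.} Let $n_\lambda(\xi)=i\varphi(\xi/\lambda)/\omega(\xi)$ and $G_\varphi=n_\lambda(D)N$. Then
\[
(\partial_t+i\omega(D))z_\varphi=G_\varphi,\qquad(\partial_t-i\omega(D))z^*_\varphi=-G_\varphi .
\]
With $g_\pm=\frac12(g^{11}-1)\pm g^{01}$, we claim that
\begin{equation}\label{paralin}
G_\varphi\equiv-g_-\partial_xz_\varphi-g_+\partial_xz_\varphi^*+\sum_j\ell_jz_{\varphi_j}.
\end{equation}
Indeed, $u=\frac12(z+\bar z)$ and $u_t=\frac1{2i}\omega(D)(z-\bar z)$. Therefore
\[
n_\lambda(D)u_{tx}=\tfrac12\partial_x(z_\varphi-z^*_\varphi),\qquad n_\lambda(D)u_{xx}+\tfrac12\partial_x(z_\varphi+z^*_\varphi)\in\F_1^{-1}.
\]
This accounts for the first two terms in \eqref{paralin}. What is left is
\begin{equation}\label{comm}
2[n_\lambda(D),g^{01}]u_{tx}+[n_\lambda(D),g^{11}]u_{xx}+n_\lambda(D)f .
\end{equation}
Expand $g$ to degree five and $f$ to degree six. The Taylor remainders contribute admissible errors in $\G^0[3]$, by Moser's inequality and the commutator bound
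\[
\|\lambda^s[n_\lambda(D),\theta]y\|_{\ell^2_\lambda L^2}\lesssim\|\theta\|_{W^{1,\infty}}\|y\|_{H^{s-2}}+\|\theta\|_{H^{s-1}}\|y\|_{L^\infty}.
\]
In this bound the first term comes from $\theta^\flat$ and the second from $\theta-\theta^\flat$.

In the polynomial part of \eqref{comm}, the blocks with $\nu_2\gtrsim\lambda$ give an element of $\F_2\subset\F_1^{-1}$. On the other blocks one factor has frequency $\zeta\approx\lambda$, and the other factors have total frequency $\zeta'=O(\nu_2)$. We have
\[
n_\lambda(\zeta+\zeta')=n_\lambda(\zeta)+\zeta'n_\lambda'(\zeta)+O(\nu_2^2\lambda^{-3}),\qquad\omega(\zeta)=\zeta+O(\lambda^{-1}),
\]
with matching bounds for derivatives. If the high factor lies in $g$ or $f$, it carries at most one derivative, which is compensated by $n_\lambda=O(\lambda^{-1})$. If it is $u_{tx}$ or $u_{xx}$, the commutator cancels $n_\lambda(\zeta)$, and $n_\lambda'=O(\lambda^{-2})$ compensates both derivatives. So all these terms lie in $\F_1^0$. Modulo $\F_1^{-1}$, the quadratic ones are sums of terms $\ell z_\psi$ and $\ell z^*_\psi$ with $\psi=\varphi$ or $\psi=\xi\varphi'$. This proves \eqref{paralin}.

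\medskip
\emph{Step 2: Diagonalization.} On frequencies in $[\lambda/4,4\lambda]$ the operator $i\omega(D)-\partial_x$ is given by a kernel of mass $O(\lambda^{-1})$. So for a coefficient $\theta$, and $y\in\G^0[1]$ with frequencies in $[\lambda/3,3\lambda]$,
\begin{equation}\label{leib}
\cL(\theta^\flat y)\equiv\theta^\flat\cL y+(\theta_t+\theta_x)y .
\end{equation}
By the implicit function theorem there are real coefficients $a,b$ with
\[
a=(1-b)g_-,\qquad(2+a)b=(1-b)g_+ .
\]
Set $y_\varphi=z_\varphi+b^\flat z^*_\varphi$. By \eqref{G-rule} and \eqref{leib},
\[
\cL y_\varphi\equiv(1-b)G_\varphi+a\,\partial_xz_\varphi+(2+a)b\,\partial_xz^*_\varphi+\tfrac12a_xz_\varphi .
\]
When we insert \eqref{paralin}, the first order terms cancel. With new $\ell_j$ and $\varphi_j$ we obtain
\begin{equation}\label{Ly}
\cL y_\varphi\equiv\sum_j\ell_jz_{\varphi_j},\qquad\text{and in particular}\quad\cL y_\varphi\in\G^0[2].
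\end{equation}

\medskip
\emph{Step 3: The terms $\ell z_\varphi$.} Take $\ell_j,\varphi_j$ from \eqref{Ly} with $\varphi=\chi$. Let $\theta_j$ be the linear part of the coefficient $(\partial_t-\partial_x)\ell_j$. To first order $\ell_j$ solves the linear Klein--Gordon equation, so $(\partial_t+\partial_x)\theta_j+\ell_j$ is a coefficient which vanishes to second order. Then \eqref{leib} and \eqref{Ly} give $\cL(\theta_j^\flat y_{\varphi_j})\equiv-\ell_jz_{\varphi_j}$. Hence
\[
Y=y_\chi+\sum_j\theta_j^\flat y_{\varphi_j}\qquad\text{satisfies}\qquad\cL Y\equiv0 .
\]

\medskip
\emph{Step 4: The remaining quadratic terms.} Let $Q$ be the quadratic part of $\cL Y$. It is the sum of an element of $\F_1^{-1}$ and terms $\ell z^*_\psi$. Like $\cL Y$, it has frequencies in $[\lambda/4,4\lambda]$. Define $\tilde B$ by multiplying the symbols of $Q$ by $i/d$, where $d=\omega(\Xi)-\Omega$. As in Proposition~\ref{p:nf}, $1/d$ is temperate.

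We claim that $\tilde B\in\F_1^{-1}$. By Lemma~\ref{l:calc}(a), only the blocks with $\nu_2\ll\nu_1\approx\lambda$ need to be checked. If the high input is $\bar z$, then $d\approx\lambda$ and $\|1/d\|_{\vec\nu}\lesssim\lambda^{-1}\nu_2^K$, which suffices. If the high input is $z$, then the terms $\ell z^*_\psi$ do not contribute, and
\[
d=\omega(\xi_1+\sigma_2\xi_2)-\omega(\xi_1)-\sigma_2\omega(\xi_2).
\]
Here $|d|\ge\omega(\xi_2)-|\xi_2|\gtrsim\nu_2^{-1}$ and $|\partial_{\xi_1}^j\partial_{\xi_2}^ld|\lesssim\lambda^{-j}\nu_2$. Thus $\|1/d\|_{\vec\nu}\lesssim\nu_2^K$, and the claim follows.

Finally let $W_\lambda=Y+\tilde B(z)$. By \eqref{dM},
\[
\cL W_\lambda=(\cL Y-Q)+\tilde B'(z)(\cN(z)+\cR)+(a^\flat\partial_x+\tfrac12a^\flat_x)\tilde B(z).
\]
Since $\tilde B$ gains a derivative, $\|\lambda^s\tilde B'(z)\cR\|_{\ell^2_\lambda L^2}\lesssim\|z\|_{H^s}\|\cR\|_{H^{s-1}}$. Together with \eqref{basic} and Lemma~\ref{l:calc}(b), this shows that $\cL W_\lambda\in\G^0[3]$. The term $E_\lambda$ collects the contributions to $Y$ of the Taylor remainder of $b$, and so it satisfies \eqref{EF}.
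\end{proof}

\section{The bootstrap and multilinear space-time estimates}\label{s:boot}

From here until the end of Section~\ref{s:life} the equation is conservative. Let $z$ be an $H^\infty$ solution on $[0,T]$ with $\|z(0)\|_{H^s}\le\epsilon$. Space-time norms are taken over $[0,T]\times\R$. Let $\Lambda\ge2^{10}$ be the absolute dyadic constant fixed after \eqref{absorb} below. We track the four quantities
\[
\begin{aligned}
\X_1^2&=\sum_\lambda\lambda^{2s}\|z_\lambda\|^2_{L^\infty_tL^2_x},&
\X_2^2&=\sum_{\lambda\ge\Lambda}\lambda^{2s}\sup_{\mu\le\lambda/\Lambda}\sup_h\mu^{s/2}\|z_\lambda z_\mu^h\|^2_{L^2_{t,x}},\\
\X_3&=\sup_{\lambda/\Lambda<\mu\le\lambda}\sup_h\lambda^{5s/4}\|\partial_x(z_\lambda\bar z_\mu^h)\|_{L^2_{t,x}},\quad&
\X_4&=\sup_\lambda\lambda^{7s/4}\|z_\lambda\|^3_{L^6_{t,x}} .
\end{aligned}
\]
Only the weights $\lambda^{2s}$ are sharp. The others leave room for losses of the form $\lambda^K$.

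\begin{proposition}\label{p:boot}
Let $C_0\ge1$ and $\eta=C_0\epsilon$, where $\epsilon$ is small depending on $C_0$. Assume that
\begin{equation}\label{boot}
\X_1\le\eta,\qquad\X_2\le\eta^2,\qquad\X_3\le\eta^2,\qquad\X_4\le\epsilon\eta .
\end{equation}
Then, with implicit constants independent of $C_0$, $\epsilon$ and $T$:
\begin{enumerate}[label=(\roman*)]
\item $\X_1\lesssim\epsilon$. Moreover $|\cE(z(T))-\cE(z(0))|\lesssim\eta^4$, where $\cE(z)\approx\|z\|_{H^s}^2$ is a fixed functional defined near $0$ in $H^s$.
\item $\X_2^2+\X_3^2\lesssim\epsilon\eta^3$.
\item $\X_4\lesssim\epsilon^2$, provided that $T\le C_0^{-18}\epsilon^{-6}$ or that the equation is defocusing.
\end{enumerate}
\end{proposition}

The proof occupies this section and the next two. We assume \eqref{boot} and $C_0^5\epsilon\le1$, so that $\eta^3\le\epsilon^2$ and $\eta^5\le\epsilon^4$. Bernstein's inequality and \eqref{basic} give
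\begin{equation}\label{A6}
\|z_\nu\|_{L^\infty_{t,x}}\lesssim\eta\nu^{1-s},\qquad\|\A\|^6_{L^6_t}\lesssim\eta^4,\qquad\|\cR\|_{L^1_tH^{s-1}}\lesssim\eta^5,
\end{equation}
as well as
\begin{equation}\label{null}
\|\partial_x(z_\nu\bar z_{\mu}^h)\|_{L^2_{t,x}}\lesssim\eta^2\nu^{1-s}\mu^{-s/4}\qquad\text{for all }\mu\le\nu .
\end{equation}
By \eqref{EF} and Minkowski's inequality, $\lambda^s\|F_\lambda\|_{L^1_tL^2_x}$ has $\ell^2$ norm $O(\eta^5)$. So we can choose a frequency envelope $c_\lambda$, with $\|c\|_{\ell^2}\lesssim1$, $c_\lambda\ge\lambda^{-1}$ and $c_\nu\le c_\lambda\max(\nu/\lambda,\lambda/\nu)$, for which
\begin{equation}\label{env}
\begin{gathered}
\epsilon^{-1}\|z_\lambda(0)\|_{L^2}+\eta^{-1}\|e_\lambda\|_{L^\infty_t}+\eta^{-5}\|F_\lambda\|_{L^1_tL^2_x}\lesssim c_\lambda\lambda^{-s},\\
\|z_\lambda z_\mu^h\|_{L^2_{t,x}}\lesssim\eta^2c_\lambda\lambda^{-s}\mu^{-s/4}\qquad\text{for }\mu\le\lambda/\Lambda .
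\end{gathered}
\end{equation}
We require the same bounds for the reflected solution.

Blocks with $n\ge4$ entries are of three kinds. A block is \emph{elliptic} if $\nu_1>8n\nu_2$, and then $|\Xi|\approx\nu_1$. A non-elliptic block is \emph{transversal} if $\Lambda\nu_{n-1}\le\nu_2$. All remaining blocks satisfy $\nu_1\approx\nu_{n-1}$. We call a block \emph{balanced} if it has this last property, with any fixed constant.

\begin{lemma}\label{l:block}
Let $M$ be a form of degree $n\ge4$, and let $M_{\vec\nu}$ be its value on arbitrary translates of $z_{\nu_1},\dots,z_{\nu_n}$. Put $\nu=\nu_1$.
\begin{enumerate}[label=(\alph*)]
\item On a transversal block,
\[
\|M_{\vec\nu}\|_{L^1_{t,x}}\lesssim\|m\|_{\vec\nu}\,\eta^nc_\nu^2\nu^{-2s}(\nu_{n-1}\nu_n)^{-s/4}\prod_{3\le j\le n-2}\nu_j^{1-s}.
\]
\item On a balanced block, $\|M_{\vec\nu}\|_{L^1_{t,x}}\lesssim\epsilon^2\eta^2\nu^{K-35s/12}$ if $n\ge6$. Also $\|M_{\vec\nu}\|_{L^1_{t,x}}\lesssim\eta^4\nu^{K-9s/4}$ if $m$ is a temperate multiple of a null factor and $n=5$, or of a product of two null factors in disjoint variables and $n=4$.
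\item On a balanced block,
\[
\Big|\iint M_{\vec\nu}\,dx\,dt\Big|\lesssim\begin{cases}\epsilon\eta^3\nu^{K-11s/4},&n=5,\\ \eta^5\nu^{K-15s/4},&n\ge6,\end{cases}
\]
provided, in the neutral case with $n=6$, that $m$ vanishes on the diagonal.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Apply \eqref{env} to the pairs $(\nu_1,\nu_{n-1})$ and $(\nu_2,\nu_n)$, and place the other factors in $L^\infty$.

(b) A factor at frequency $\approx\nu$ has $L^6_{t,x}$ norm $\lesssim(\epsilon\eta)^{1/3}\nu^{-7s/12}$. For $n\ge6$ we place the six highest factors in $L^6$, and at least five of them have frequency $\approx\nu$. A null factor differentiates the product of the two corresponding entries, so \eqref{null} applies to that pair. For $n=4$, one pair gives $\eta^2\nu^{1-5s/4}$ and the other at most $\eta^2\nu^{1-s}$. For $n=5$ we place the other three factors in $L^6$. Apart from $\nu^K$, this gives $\nu^{-s-7s/4}$ if the pair contains the lowest frequency, and $\nu^{-5s/4-7s/6}$ if it does not.

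(c) Suppose first that $\Lambda\nu_n\le\nu_1$. We apply \eqref{env} to this pair, and place three more factors in $L^6$ and the rest in $L^\infty$. This gives
\begin{equation}\label{one-pair}
\|M_{\vec\nu}\|_{L^1_{t,x}}\lesssim\epsilon\eta^3\nu^{K-11s/4}(\eta\nu^{-s})^{n-5},
\end{equation}
which is enough. Otherwise all frequencies are comparable. If $n\ge7$, six $L^6$ bounds and one $L^\infty$ bound give $\eta^5\nu^{K-9s/2}$.

If $n=5$ or $6$, we apply Lemma~\ref{l:div}(c); note that a signature of odd length is never neutral. The terms with a null factor satisfy \eqref{one-pair}, by \eqref{null}. In the term divisible by $\Omega$ we integrate by parts in time, using \eqref{dM}. The boundary terms and the terms containing $\cR$ are $O(\eta^n\nu^{K-ns})$. In the other terms one entry is replaced by $\chi_{\nu_j}(D)\cN(z)$. Placing its two highest inputs in $L^6$ gives
\[
\|\chi_{\nu_j}(D)\cN(z)\|_{L^3_{t,x}}\lesssim(\epsilon\eta)^{2/3}\nu^{K-7s/12}.
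\]
With four more factors in $L^6$ we obtain $\epsilon^2\eta^2\nu^{K-35s/12}(\eta\nu^{-s})^{n-5}$, which is better than \eqref{one-pair}.
\end{proof}

\begin{corollary}\label{c:int}
The following bounds hold with arbitrary translates of $z$ as entries.
\begin{enumerate}[label=(\alph*)]
\item If $\mu\le\lambda$ and $J\in\F_2^0[5]\cap\F_3(\mu)$, then $|\iint J|\lesssim\epsilon\eta^3c_\lambda^2\lambda^{-2s}\mu^{-2s/3}$.
\item If $J\in\F_4[6]$, and its neutral sextic symbols vanish on the diagonal, then $|\iint J|\lesssim\eta^5\lambda^{K-15s/4}$.
\end{enumerate}
\end{corollary}

\begin{proof}
Elliptic blocks have zero integral in $x$. By Lemma~\ref{l:block}(a), the transversal blocks contribute in case (a) at most
\[
\eta^5\sum_{\nu\gtrsim\lambda}(\nu/\lambda)^Kc_\nu^2\nu^{-2s}\sum_{\nu_3\gtrsim\mu}\nu_3^{K-s}\lesssim\eta^5c_\lambda^2\lambda^{-2s}\mu^{K-s},
\]
and in case (b) at most $\eta^6\lambda^{K-4s}$. In case (a) the balanced blocks contribute $\epsilon\eta^3\lambda^{K-11s/4}\le\epsilon\eta^3c_\lambda^2\lambda^{-8s/3}$, by Lemma~\ref{l:block}(c) for $n=5$ and Lemma~\ref{l:block}(b) for $n\ge6$. In case (b) they are covered by Lemma~\ref{l:block}(c).
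\end{proof}

\section{Density-flux identities and energy estimates}\label{s:energy}

The goal of this section is to construct conservation laws whose errors are integrable in space and time, and to deduce Proposition~\ref{p:boot}(i). All corrections come from the next statement.

\begin{proposition}\label{p:corr}
Let $k\ge0$ and $R\in\F_2^k[4]$. Assume that the neutral quartic symbol $r$ of $R$ vanishes on the diagonal. Then there are $\tilde M,\tilde P\in\F_2^k[4]$, depending only on $R$ and the equation, so that
\begin{equation}\label{corr}
\|R(z)+\partial_t\tilde M(z)+\partial_x\tilde P(z)\|_{L^1_{t,x}}\lesssim\eta^4c_\lambda^2\lambda^{k-2s}.
\end{equation}
Their neutral quartic symbols satisfy
\begin{equation}\label{diag}
\tilde p-\omega'(\xi)\tilde m=i\,\partial_{\xi_1}r\qquad\text{at }(\xi,\xi,\xi,\xi).
\end{equation}
\end{proposition}

\begin{proof}
We treat the terms of $R$ in order of increasing degree $n$. Each is split, using the partition of unity $\prod\chi_{\nu_j}(\xi_j)$, according to the three kinds of blocks. This splitting is symmetric, and only the balanced part is present near the diagonal.

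Dividing the elliptic part by $i\Xi$ writes it as the $x$-derivative of an element of $\F_2^k$, which we absorb into $\tilde P$. The transversal part satisfies \eqref{corr} by Lemma~\ref{l:block}(a). So does the balanced part if $n\ge6$, by Lemma~\ref{l:block}(b), since $\lambda^{K-9s/4}\le c_\lambda^2\lambda^{-2s}$.

Let $r_{\rm bal}$ be a balanced symbol with $n=4$ or $5$. Lemma~\ref{l:div} provides $\tilde m,\tilde p$ so that
\begin{equation}\label{left}
r_{\rm bal}-i\Omega\tilde m+i\Xi\tilde p
\end{equation}
is a sum of terms with two null factors in disjoint variables if $n=4$, or with one null factor if $n=5$. We multiply this decomposition by a temperate cutoff which equals one on the support of $r_{\rm bal}$ and is supported where $\nu_1\approx\nu_{n-1}\gtrsim\lambda$. Then \eqref{left} is acceptable by Lemma~\ref{l:block}(b), and the corrections lie in $\F_3\subset\F_2^k$.

By \eqref{dM}, each density correction produces two more terms. The one containing $\cR$ is $O(\eta^8\lambda^{K-3s})$ in $L^1_{t,x}$, by \eqref{ft2} and \eqref{A6}. The one containing $\cN$ lies in $\F_3[n+1]$, and we add it to the terms of $R$ not yet treated. No density corrections are made for $n\ge6$, so the process ends.

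In the neutral quartic case, \eqref{left} vanishes to second order on the diagonal, where also $\Omega=\Xi=0$. Differentiating it in $\xi_1$ gives \eqref{diag}.
\end{proof}

We apply this to two families of densities. Let $V$ be the form with signature $(+,-)$ and symbol
\[
\vel(\xi_1,\xi_2)=\frac{\omega(\xi_1)-\omega(\xi_2)}{\xi_1-\xi_2}=\frac{\xi_1+\xi_2}{\omega(\xi_1)+\omega(\xi_2)}.
\]

\subsection{Densities with loss}\label{ss:loss}
Let $M$ be a form of signature $(+,-)$ whose symbol $m$ is supported where $\langle\xi_1\rangle\approx\langle\xi_2\rangle\approx\lambda$. Let $P$ have symbol $\vel m$. By \eqref{v-eq}, $\partial_tM(v)+\partial_xP(v)$ is the sum of an expression $R\in\F_2[4]$ and of terms containing $\cR$. The latter are $O(\eta^6\lambda^{K-2s})$ in $L^1_{t,x}$. The quartic part of $R$ is neutral, and its symbol $r[m]$ is the symmetrization of
\begin{equation}\label{r-m}
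m(\xi_1-\xi_2+\xi_3,\xi_4)\,\mathsf c(\xi_1,\xi_2,\xi_3)+m(\xi_1,\xi_2-\xi_3+\xi_4)\,\overline{\mathsf c(\xi_2,\xi_3,\xi_4)} .
\end{equation}
It vanishes on the diagonal because $\Re\gamma=0$. Proposition~\ref{p:corr} then yields expressions
\[
M^\sharp=M(v)+\tilde M(z),\qquad P^\sharp=P(v)+\tilde P(z)
\]
in $\F_2$ which satisfy
\begin{equation}\label{df-loss}
\|\partial_tM^\sharp+\partial_xP^\sharp\|_{L^1_{t,x}}\lesssim\eta^4\lambda^{K-2s}.
\end{equation}

\subsection{Densities without loss}
Let $\lambda\ge\Lambda$. Since $a$ is real,
\begin{equation}\label{W-df}
\partial_t|W_\lambda|^2+\partial_x\big(V(W_\lambda)+a^\flat|W_\lambda|^2\big)=2\Re(\overline{W_\lambda}\,\cL W_\lambda).
\end{equation}
By \eqref{W}, \eqref{EF} and \eqref{env}, the right side is an expression $R\in\F_2^0[4]$ plus an error of size $O(\eta^6c_\lambda^2\lambda^{-2s})$ in $L^1_{t,x}$. The terms $E_\lambda$, $F_\lambda$ and the Taylor remainder of $a$ do not affect the parts of \eqref{W-df} of degree at most four. So Lemma~\ref{l:inv} applies, and the neutral quartic symbol of $R$ vanishes on the diagonal. Adding the corrections of Proposition~\ref{p:corr}, with $k=0$, we obtain a density $\bM_\lambda$ and a flux $\bP_\lambda$ with
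\begin{equation}\label{df-sharp}
\|\partial_t\bM_\lambda+\partial_x\bP_\lambda\|_{L^1_{t,x}}\lesssim\eta^4c_\lambda^2\lambda^{-2s}.
\end{equation}
On frequencies in $[\lambda/4,4\lambda]$ the form $V$ has a kernel of bounded mass. Therefore
\begin{equation}\label{structure}
\bM_\lambda-|z_\lambda^+|^2,\ \ \bP_\lambda-V(z_\lambda^+)\ \in\ \F_2^0[3]+O_{L^1_x}(\A^6e_\lambda^2).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{p:boot}(i)]
For $\lambda\ge\Lambda$ let $\cE_\lambda$ be the sum of $\Re\int\bM_\lambda\,dx$ and its counterpart for negative frequencies. For the finitely many $\lambda<\Lambda$ let $\cE_\lambda=\Re\int M^\sharp dx$, with $m=\chi_\lambda(\xi_1)\chi_\lambda(\xi_2)$. These are functionals of $z(t)$ alone. By \eqref{ft1}, \eqref{df-loss}, \eqref{df-sharp} and \eqref{structure},
\[
\cE_\lambda=\|z_\lambda\|_{L^2}^2+O(\A e_\lambda^2),\qquad|\cE_\lambda(t)-\cE_\lambda(0)|\lesssim\eta^4c_\lambda^2\lambda^{-2s}.
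\]
Hence $\|z_\lambda(t)\|_{L^2}^2\lesssim(\epsilon^2+\eta^3)c_\lambda^2\lambda^{-2s}$, which gives $\X_1\lesssim\epsilon$. By \eqref{basic}, the functional $\cE=\sum\lambda^{2s}\cE_\lambda$ has the required properties.
\end{proof}

With this improved bound, \eqref{structure}, \eqref{ft1} and \eqref{ft2} give
\begin{equation}\label{size}
\|\bM_\lambda\|_{L^\infty_tL^1_x}\lesssim\epsilon^2c_\lambda^2\lambda^{-2s},\qquad\|(M^\sharp,P^\sharp)\|_{L^\infty_t(L^1_x\cap L^\infty_x)}\lesssim\epsilon^2\lambda^{K-2s}.
\end{equation}

\section{Interaction Morawetz estimates}\label{s:mor}

Here we prove parts (ii) and (iii) of Proposition~\ref{p:boot}. Suppose that $\partial_tM_j+\partial_xP_j=R_j$ for $j=1,2$. Differentiating $\iint_{y<x}M_1(x)M_2(y)\,dx\,dy$ in time, we find
\begin{equation}\label{IM}
\Big|\iint(P_1M_2-M_1P_2)\,dx\,dt\Big|\lesssim\prod_{j=1,2}\big(\|M_j\|_{L^\infty_tL^1_x}+\|R_j\|_{L^1_{t,x}}\big).
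\end{equation}

\subsection{Separated frequencies}
Let $\mu\le\lambda/\Lambda$. With $\rho(\xi)=\omega(\xi)+\xi$ we have
\[
1-\vel(\xi_1,\xi_2)=\frac2{1+\rho(\xi_1)\rho(\xi_2)}.
\]
This symbol has a kernel of mass $O(\lambda^{-2})$ on positive frequencies $\approx\lambda$. Its reciprocal has a kernel of mass $O(\mu^2)$ on frequencies $\lesssim\mu$. Let $M_\mu$ have symbol $\chi_\mu(\xi_1)\chi_\mu(\xi_2)/(1-\vel)$. Its flux $P_\mu$ satisfies $M_\mu(z)-P_\mu(z)=|z_\mu|^2$, and by Cauchy--Schwarz
\begin{equation}\label{absorb}
\big\|\big(|z_\lambda^+|^2-V(z_\lambda^+)\big)M_\mu(z^h)\big\|_{L^1_{t,x}}\le C_*\frac{\mu^2}{\lambda^2}\sup_{h'}\|z_\lambda^+z_\mu^{h'}\|^2_{L^2_{t,x}}.
\end{equation}
The constant $C_*$ is absolute, and we fix $\Lambda$ so that $\Lambda^2\ge2C_*$.

Apply \eqref{IM} to $(\bM_\lambda,\bP_\lambda)$ and to the translate by $h$ of $(M_\mu^\sharp,P_\mu^\sharp)$. By \eqref{df-loss}, \eqref{df-sharp} and \eqref{size}, the right side is $O(\epsilon^4c_\lambda^2\lambda^{-2s}\mu^{K-2s})$. The contribution of the last term in \eqref{structure} obeys the same bound, by \eqref{A6} and the $L^\infty$ estimate in \eqref{size}. The quartic part of the integrand is
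\[
V(z_\lambda^+)M_\mu(z^h)-|z_\lambda^+|^2P_\mu(z^h)=|z_\lambda^+z_\mu^h|^2-\big(|z_\lambda^+|^2-V(z_\lambda^+)\big)M_\mu(z^h).
\]
All other terms lie in $\F_2^0[5]\cap\F_3(\mu)$, so Corollary~\ref{c:int}(a) applies to them. We take the supremum over $h$, which is finite because $T$ is, and absorb \eqref{absorb}. The result is
\[
\sup_h\|z_\lambda^+z_\mu^h\|^2_{L^2_{t,x}}\lesssim\epsilon\eta^3c_\lambda^2\lambda^{-2s}\mu^{-2s/3}.
\]
Adding the reflected estimate and summing in $\lambda$ gives $\X_2^2\lesssim\epsilon\eta^3$.

\subsection{Comparable frequencies}
Let $\psi$ be a real cutoff which is smooth on the scale $\lambda$ and supported where $\langle\xi\rangle\approx\lambda$. We require $\psi=1$ on the support of $\chi_\mu$ for $\lambda/\Lambda<\mu\le\lambda$. Put $\phi=\psi^3$, and let $S$ be the form of signature $(+,-)$ with symbol
\[
(\xi_1-\xi_2)\sqrt{2\kappa_0(\xi_1,\xi_2)}\,\phi(\xi_1)\phi(\xi_2),\qquad\kappa_0(\xi_1,\xi_2)=\frac{\omega'(\xi_1)-\omega'(\xi_2)}{\xi_1-\xi_2}.
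\]
Like $\kappa$, the function $\kappa_0$ is an average of $\omega''$, so all its real powers are temperate.

\begin{lemma}\label{l:mor}
There is $J\in\F_4[6]$, with entries $z$ and $z^h$, so that uniformly in $h$
\begin{equation}\label{mor}
\Big|\,\|S(v,v^h)\|^2_{L^2_{t,x}}+\iint J\,dx\,dt\,\Big|\lesssim\epsilon^4\lambda^{K-4s}.
\end{equation}
For $h=0$, the neutral sextic symbol of $J$ equals $-\phi^4\Gamma/(4\omega)$ on the diagonal.
\end{lemma}

\begin{proof}
We use Section~\ref{ss:loss} with the symbols $m_0=\phi(\xi_1)\phi(\xi_2)$ and $m_1=(\xi_1+\xi_2)m_0$. By \eqref{IM}, the function
\[
I=\big(P_1^\sharp(M_0^\sharp)^h-M_1^\sharp(P_0^\sharp)^h\big)-\big(P_0^\sharp(M_1^\sharp)^h-M_0^\sharp(P_1^\sharp)^h\big)
\]
has space-time integral $O(\epsilon^4\lambda^{K-4s})$. The terms of $I$ containing some $\tilde M_j$ or $\tilde P_j$ lie in $\F_4[6]$, and we put them into $J$. What remains is a form of signature $(+,-,+,-)$ in $(v,v,v^h,v^h)$, with symbol
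\[
(\xi_1+\xi_2-\xi_3-\xi_4)\big(\vel(\xi_1,\xi_2)-\vel(\xi_3,\xi_4)\big)\Phi,\qquad\Phi=\prod_{j=1}^4\phi(\xi_j).
\]
After integration in $x$, only its values on $\Xi=0$ matter. By \eqref{param} and \eqref{Omega} these are $8\alpha^2\kappa\Phi$. On the same hyperplane the symbol of $|S(v,v^h)|^2$ is
\[
8\alpha^2\sqrt{\kappa_0(\xi_1,\xi_4)\kappa_0(\xi_2,\xi_3)}\;\Phi .
\]
The square root equals $\kappa$ when $\beta=0$. So the two symbols differ by a temperate multiple of $\alpha^2\beta\Phi$. By \eqref{Omega} we can write this difference as $\Omega q$, where $q$ is a temperate multiple of $(\xi_1-\xi_4)\Phi$.

Let $Q$ be the form with symbol $q$. We integrate the term $\Omega Q$ by parts in time, using \eqref{v-eq}. By \eqref{ft2}, the boundary terms and the terms containing $\cR$ are $O(\epsilon^4\lambda^{K-4s})$. In the other terms one entry of $Q$ is replaced by $C+\cN_4$. They lie in $\F_4[6]$, and we put them into $J$ as well. This proves \eqref{mor}.

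Now let $h=0$. The sextic terms coming from $Q$ vanish on the diagonal, because $q$ does and $C$ has signature $(+,-,+)$. The others come from $I=2(P_1^\sharp M_0^\sharp-M_1^\sharp P_0^\sharp)$. By \eqref{diag}, their value at $(\xi,\dots,\xi)$ is
\[
2m_0(\tilde p_1-\omega'\tilde m_1)-2m_1(\tilde p_0-\omega'\tilde m_0)=2i\phi(\xi)^2\,\partial_{\xi_1}r[m_1-2\xi m_0],
\]
where $\xi$ is held fixed. The symbol $m_1-2\xi m_0$ vanishes at $(\xi,\xi)$. So for this symbol the first order Taylor polynomial of \eqref{r-m} is
\[
\phi(\xi)^2\big[(\xi_1-\xi_2+\xi_3+\xi_4-2\xi)\gamma+(\xi_1+\xi_2-\xi_3+\xi_4-2\xi)\bar\gamma\big].
\]
Symmetrization replaces $\partial_{\xi_1}$ by $\frac12(\partial_{\xi_1}+\partial_{\xi_3})$, which gives $\phi^2\gamma$. The diagonal value is therefore $2i\phi^4\gamma$, and we conclude by \eqref{gamma}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:boot}(ii)]
It remains to bound $\X_3$. Both $J$ and $|S(v,v^h)|^2-|S(z,z^h)|^2$ lie in $\F_4[5]$. So \eqref{mor} and Corollary~\ref{c:int}(a), with $\mu=\lambda$, give
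\[
\sup_h\|S(z,z^h)\|^2_{L^2_{t,x}}\lesssim\epsilon\eta^3\lambda^{-8s/3}.
\]
Let $\lambda/\Lambda<\mu\le\lambda$. The symbol of $\partial_x(z_\lambda\bar z_\mu^h)$ is that of $S$ multiplied by $i\chi_\lambda(\xi_1)\chi_\mu(\xi_2)/\sqrt{2\kappa_0}$. Hence $\partial_x(z_\lambda\bar z_\mu^h)$ is a superposition, of mass $O(\lambda^K)$, of translates of the functions $S(z,z^{h'})$. Since $\frac83>\frac52$, we get $\X_3^2\lesssim\epsilon\eta^3$.
\end{proof}

\subsection{The $L^6$ bound}
We can now finish the proof of the bootstrap proposition.

\begin{proof}[Proof of Proposition~\ref{p:boot}(iii)]
Suppose first that $T\le C_0^{-18}\epsilon^{-6}$. We apply the Gagliardo--Nirenberg inequality $\|y\|_{L^3}^3\lesssim\|y\|_{L^1}^{5/3}\|y_x\|_{L^2}^{4/3}$ to $y=|z_\lambda|^2$, and then H\"older's inequality in time. By \eqref{boot},
\[
\|z_\lambda\|^6_{L^6_{t,x}}\lesssim T^{1/3}(\eta^2\lambda^{-2s})^{5/3}(\eta^2\lambda^{-5s/4})^{4/3}\le\epsilon^4\lambda^{-5s}.
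\]
This gives $\X_4\lesssim\epsilon^2$.

Suppose now that the equation is defocusing. The function $\Gamma$ is a polynomial in $\omega$ and $\xi$, hence a Laurent polynomial in $\rho\in(0,\infty)$. It has no zeros, so $-\Gamma\gtrsim\langle\xi\rangle^{-K}$, and all real powers of $-\Gamma$ are temperate. Let $\vartheta=\psi^2(-\Gamma/(4\omega))^{1/6}$. By Lemma~\ref{l:mor} with $h=0$, the expression $J-|\vartheta(D)z|^6$ satisfies the hypothesis of Corollary~\ref{c:int}(b). Therefore
\[
\|S(v,v)\|^2_{L^2_{t,x}}+\|\vartheta(D)z\|^6_{L^6_{t,x}}\lesssim(\epsilon^4+\eta^5)\lambda^{K-15s/4}.
\]
The multiplier $\chi_\lambda/\vartheta$ has a kernel of mass $O(\lambda^K)$. Since $\frac{15}4>\frac72$, we again get $\X_4\lesssim\epsilon^2$.
\end{proof}

\section{The \texorpdfstring{$\epsilon^{-8}$}{} lifespan and global solutions}\label{s:life}

Time reversal preserves the class of equations and replaces $\Gamma(\xi)$ by $\overline{\Gamma(-\xi)}$. So it suffices to consider positive times. We also take $H^\infty$ data, since the general case follows by approximation and Fatou's lemma.

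For such data the quantities $\X_j$ are continuous in $T$. At $T=0$ we have $\X_1\lesssim\epsilon$, and the other three vanish. If $C_0$ is a large enough constant, then Proposition~\ref{p:boot} improves each bound in \eqref{boot} by a factor of two. By continuity and the local theory, the solution exists and satisfies the conclusions of Proposition~\ref{p:boot} on every interval $[0,T]$ allowed in part (iii).

\begin{proof}[Proof of Theorem~\ref{t:long}]
Choose $C_1$ so that $C_1^{-1}\|z\|_{H^s}^2\le\cE(z)\le C_1\|z\|_{H^s}^2$. Then $\cE(z(0))\le C_1\epsilon^2$. At any time when $\cE\le2C_1\epsilon^2$ we have $\|z\|_{H^s}\le2C_1\epsilon$. We restart the argument above at that time, with $2C_1\epsilon$ in place of $\epsilon$. The solution extends for a further time $\approx\epsilon^{-6}$ and keeps size $O(\epsilon)$, while $\cE$ changes by $O(\epsilon^4)$. The functional $\cE$ is the same at each step. So the step can be taken $\gtrsim\epsilon^{-2}$ times before $\cE$ reaches $2C_1\epsilon^2$, and this covers a time $\gtrsim\epsilon^{-8}$.
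\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:global}]
Now every $T$ is allowed. The solution is global, with $\X_1\lesssim\epsilon$ and $\|z_\lambda\|_{L^6_{t,x}}\lesssim\epsilon^{2/3}\lambda^{-7s/12}$. Summing in $\lambda$ gives the $L^6$ bound.
\end{proof}

\section{Norm growth on the \texorpdfstring{$\epsilon^{-4}$}{} time scale}\label{s:growth}

We compare the solution with a wave packet so wide that dispersion is negligible, and whose amplitude solves an ODE which blows up. Only Sections~\ref{s:not}--\ref{s:para} are used, together with the linear Strichartz estimate.

By van der Corput's lemma, the kernel of $e^{-it\omega(D)}\chi_\nu(D)^2$ is $O(\nu^{3/2}|t|^{-1/2})$. The $TT^*$ argument then gives $\|e^{-it\omega(D)}y_\nu\|_{L^4_tL^\infty_x}\lesssim\nu^{3/4}\|y\|_{L^2}$. Consequently, on any time interval starting at $0$,
\begin{equation}\label{str}
\|\A(y)\|_{L^4_t}\lesssim\|y(0)\|_{H^{s-K}}+\|(\partial_t+i\omega(D))y\|_{L^1_tH^{s-K}}.
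\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:growth}]
We may assume that $s$ is large. After reversing time if necessary, there is $\xi_0$ so that $\gamma_0=\gamma(\xi_0)$ has positive real part.

\medskip
\emph{Step 1: The approximate solution.} Let $\Psi_0\ne0$ be a Schwartz function, and solve $\partial_\tau\Psi=\gamma_0|\Psi|^2\Psi$ with $\Psi(0)=\Psi_0$. Then
\[
|\Psi(\tau,y)|^2=\frac{|\Psi_0(y)|^2}{1-2\tau\Re\gamma_0\,|\Psi_0(y)|^2}.
\]
At the blow-up time the denominator vanishes at least to second order at a maximum point of $|\Psi_0|$. So $\|\Psi(\tau)\|_{L^2}\to\infty$, and we can fix an earlier time $\tau_1$ with $\|\Psi(\tau_1)\|_{L^2}\ge2A$. On $[0,\tau_1]$ the profile is bounded in the Schwartz space.

Let $L_0$ be a large constant and $\epsilon\le L_0^{-1}$. Implicit constants below may depend on $\Psi$ and $\xi_0$, but not on $L_0$ or $\epsilon$. Put
\[
L=L_0\epsilon^{-2},\qquad\delta=\epsilon L^{-1/2},\qquad t_*=\tau_1\delta^{-2}=\tau_1L_0\epsilon^{-4},
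\]
and define on $[0,t_*]$
\[
w_0=\delta\,e^{i(x\xi_0-t\omega(\xi_0))}\,\Psi\Big(\delta^2t,\frac{x-\omega'(\xi_0)t}L\Big),\qquad w=\chi_1(D-\xi_0)w_0 .
\]
We have $\|w(0)\|_{H^s}\le\epsilon$ if $\Psi_0$ was chosen with $\|\Psi_0\|_{L^2}\le(3+|\xi_0|)^{-s}$.

For all $j$ and $k$ we have $\|(D-\xi_0)^jw_0\|_{H^k}\lesssim\epsilon L^{-j}$, and likewise for $\partial_tw_0$, while $\|w_0\|_{W^{k,\infty}}\lesssim\delta$. Taylor expansion of $\omega$ at $\xi_0$ shows that $(\partial_t+i\omega(D))w_0=\gamma_0|w_0|^2w_0+O(\epsilon L^{-2})$ in $H^s$. Taylor expansion of $\mathsf c$ at $(\xi_0,\xi_0,\xi_0)$ shows that $C(w_0)=\gamma_0|w_0|^2w_0+O(\delta^2\epsilon L^{-1})$, and $\delta^2\le L^{-1}$. The truncation only adds errors $O(\epsilon L^{-2})$. Since $t_*L^{-2}=\tau_1/L_0$, we obtain
\begin{equation}\label{res}
\|(\partial_t+i\omega(D))w-C(w)\|_{L^1_tH^s}\lesssim\epsilon/L_0 .
\end{equation}
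Also $\A(w)\lesssim\delta$. So there is $C_1$, independent of $L_0$ and $\epsilon$, with $\|w\|_{L^\infty_tH^s}\le C_1\epsilon$ and $\|\A(w)\|_{L^2_t}\le C_1$.

\medskip
\emph{Step 2: The difference.} Let $z$ be the solution with $z(0)=w(0)$. Assume that on some interval $[0,T]\subset[0,t_*]$
\begin{equation}\label{boot2}
\|z\|_{L^\infty_tH^s}\le4C_1\epsilon,\qquad\|\A(z)\|_{L^2_t}\le4C_1 .
\end{equation}
Set $d=z-w$ and $\mathcal B=\A(z)+\A(w)$. Fix $\lambda_*\ge2^{10}$ so large that for $\lambda\ge\lambda_*$ the sum defining $e_\lambda$ only involves frequencies where $\hat w$ vanishes. For these $\lambda$, Proposition~\ref{p:para} and \eqref{ft1} give
\[
\|\lambda^s(W_\lambda-d_\lambda^+)\|_{\ell^2_\lambda L^2}\lesssim\epsilon^2,\qquad\|\lambda^s\cL W_\lambda\|_{\ell^2_\lambda L^2}\lesssim\mathcal B^2(\|d\|_{H^s}+\epsilon^2),
\]
and the same holds at negative frequencies.

For the frequencies below $\lambda_*$ we use $v$. By \eqref{ft0} we have $\|v-z\|_{H^{s-K}}\lesssim\epsilon\A(z)\lesssim\epsilon^2$, and the last three terms in \eqref{v-eq} are $O(\mathcal B^2\epsilon^2)$ in $H^{s-K}$. Each term of $C(w+d)-C(w)$ contains a factor $d$. Since $w$ has bounded frequency, such a factor can be taken to carry the highest frequency, up to a constant. We place it in $L^2$ and get
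\[
\|(\partial_t+i\omega(D))v-C(w)\|_{H^{s-K}}\lesssim\mathcal B^2(\|d\|_{H^s}+\epsilon^2).
\]
The operators $\cL-\partial_t$ and $i\omega(D)$ are skew-adjoint. So the last two displays and \eqref{res} give
\[
\|d(t)\|_{H^s}\lesssim\frac\epsilon{L_0}+\int_0^t\mathcal B^2\|d\|_{H^s}\,dt' .
\]
Since $\|\mathcal B\|_{L^2_t}\le5C_1$, Gr\"onwall's inequality yields $\|d\|_{L^\infty_tH^s}\lesssim\epsilon/L_0$.

\medskip
\emph{Step 3: Conclusion.} By \eqref{str} we now have $\|\A(v-w)\|_{L^4_t}\lesssim\epsilon/L_0$. Moreover $\A(v-z)\lesssim\epsilon\A(z)$, so $\A(z)\le2\A(w)+2\A(v-w)$. Hence
\[
\|\A(z)\|_{L^2_t}\le2C_1+O(t_*^{1/4}\epsilon/L_0)=2C_1+O(L_0^{-3/4}).
\]
For large $L_0$ both bounds in \eqref{boot2} are improved. By continuity the solution exists up to time $t_*$, and
\[
\|u[t_*]\|_{\cH^1}\ge\|z(t_*)\|_{L^2}\ge\epsilon\|\Psi(\tau_1)\|_{L^2}-O(\epsilon/L_0)\ge A\epsilon .
\]
This proves the theorem with $C_A=\tau_1L_0$.
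\end{proof}

\end{document}
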